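\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algpseudocode}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Ot}{\widetilde{\mathcal{O}}}
\newcommand{\prox}{\mathrm{prox}}
\newcommand{\mc}{\mathrm{mc}}

\title{Non-Stationary Primal-Dual Algorithms for the\\ Held--Karp Relaxation in Almost-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
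We develop two non-stationary primal-dual algorithms and use them to approximate the Held--Karp relaxation of the traveling salesman problem (TSP).
The first algorithm handles covering constraints over an arbitrary compact convex set of nonnegative vectors.
Its relative error decreases at an $\Oc(1/k)$ rate, where $k$ counts iterations, and its constant is polylogarithmic in the width and in the number of constraints.
It stores no multiplier for individual constraints.
The second algorithm uses this property to maximize the minimum cut of a graph with $m$ edges over any such set of edge weights.
It reaches relative error $\eps$ with $\Ot(1/\eps)$ separable concave maximizations over the set and $\Ot(m/\eps)$ further operations.
As a consequence, we compute a $(1+\eps)$-approximate solution of the Held--Karp relaxation of the \emph{asymmetric} TSP in randomized time $m^{1+o(1)}/\eps$.
To the best of our knowledge, no almost-linear bound was available for this problem, even for constant $\eps$.
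For the symmetric metric TSP we obtain $\Ot(m/\eps)$ work and $\Ot(1/\eps)$ depth, improving the known $\Ot(m/\eps^2)$ work and $\Ot(1/\eps^4)$ depth.

\medskip
\noindent\textbf{Keywords:} Non-stationary primal-dual method; Held--Karp relaxation; asymmetric traveling salesman problem; width-independent convergence rate; minimum cut.

\medskip
\noindent\textbf{AMS subject classifications:} 90C05, 90C25, 90C27, 68W25.
\end{abstract}

\section{Introduction}\label{sec:intro}

\paragraph{Problem statement}
Let $G=(V,E)$ be a strongly connected digraph with $n\ge2$ vertices, $m$ arcs, and costs $c\in\R^E_+$.
Our main object is the linear program
\begin{equation}\label{eq:atsp}
F^\star_{\rm a}:=\min_{x\in\R^E_+}\Big\{\ip{c,x}\ \ \text{s.t.}\ \ x(\delta^+(v))=x(\delta^-(v))\ \ (v\in V),\quad x(\delta^+(S))\ge1\ \ (\emptyset\ne S\subsetneq V)\Big\},
\end{equation}
where $\delta^+(S)$ and $\delta^-(S)$ are the sets of arcs leaving and entering $S$, and $x(E'):=\sum_{e\in E'}x_e$.
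This is the Held--Karp relaxation \cite{HK70} of the asymmetric TSP, in the form that allows a tour to revisit vertices \cite{STV20}.
Its counterpart on a connected undirected graph is
\begin{equation}\label{eq:stsp}
F^\star_{\rm s}:=\min_{x\in\R^E_+}\Big\{\ip{c,x}\ \ \text{s.t.}\ \ x(\delta(S))\ge2\ \ (\emptyset\ne S\subsetneq V)\Big\},
\end{equation}
where the cut $\delta(S)$ consists of the edges with exactly one end in $S$.
The value $F^\star_{\rm s}$ is the Held--Karp bound of the shortest-path metric of $G$ \cite{GB93}.

A vector that satisfies the equations in \eqref{eq:atsp} is a \emph{circulation}.
For a circulation we have $x(\delta(S))=2x(\delta^+(S))$, where $\delta(S)$ ignores directions.
After the objective is turned into a budget, both programs therefore take the max-min form
\begin{equation}\label{eq:maxmin}
\lambda^\star:=\max_{x\in Q}\Big\{\mc(x):=\min_{\emptyset\ne S\subsetneq V}x(\delta(S))\Big\},
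\end{equation}
where $Q\subset\R^E_+$ is compact and convex.

\paragraph{A brief overview of existing methods}
The Held--Karp relaxation is the standard lower bound for the TSP.
Solving \eqref{eq:atsp} is also the first step of the sublogarithmic and constant-factor approximation algorithms for the asymmetric problem \cite{AGMOS17,STV20,TV22}.
Three lines of work on such programs are relevant here.

The first is general linear programming.
Cutting-plane methods \cite{LSW15} with a minimum-cut separation routine solve both programs to high accuracy in $\Ot(m^3)$ operations.
The usual compact flow formulations have $\Theta(mn)$ variables.

The second is Lagrangian relaxation for \eqref{eq:stsp}.
Plotkin, Shmoys, and Tardos \cite{PST95} obtained relative error $\eps$ in time $\Ot(n^4/\eps^2)$, and Garg and Khandekar reduced this to $\Ot(m^2/\eps^2)$, see \cite{Kha04}.
Chekuri and Quanrud \cite{CQ17} reached $\Ot(m/\eps^2)$ by integrating multiplicative weights with Karger's minimum-cut algorithm \cite{Kar00}.
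Koh, Weinstein, and Yingchareonthawornchai \cite{KWY25} gave a parallel algorithm with $\Ot(m/\eps^4)$ work and $\Ot(1/\eps^4)$ depth.

The third is acceleration for packing and covering programs whose matrix is given explicitly.
Coordinate methods solve these in nearly linear time with a factor $1/\eps$ \cite{AO19,WRM16}.
Diakonikolas and Kornowski \cite{DK26} recently showed that $\Ot(1/\eps)$ matrix-vector products suffice.
These bounds are \emph{width-independent}: they depend at most polylogarithmically on the width, that is, on the largest value that a normalized constraint can take.

\paragraph{Motivation}
These results leave two questions.
Can \eqref{eq:atsp} be approximated in almost-linear time at all?
And can the accelerated factor $1/\eps$ be attained for either relaxation, together with an almost-linear dependence on $m$?

The first question is difficult because \eqref{eq:atsp} is not a covering program.
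Flow conservation cannot simply be relaxed by a factor $1\pm\eps$, since the imbalances of the vertices add up over a set $S$.
The second is difficult because even the minimum cuts of a graph can number $\binom n2$.
A nearly linear iteration has no time to update one multiplier per relevant constraint.

We answer both questions with a method whose form resembles the non-stationary strategy of Tran-Dinh and Zhu \cite{TZ20}.
They apply an accelerated scheme with momentum weights $\tau_k$ to a penalized problem and increase the penalty at every iteration.
Their basic rule, with a shift of index, is $\rho_k=(1-\tau_k)\rho_{k+1}$.
In \cite{TZ20} this rule makes a quadratic augmented Lagrangian telescope.
Our averaging step satisfies the same rule with an exponential penalty, where it has two further effects.
The multipliers evolve multiplicatively while remaining an explicit function of the primal iterate $x^k$, so they need not be stored.
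In addition, $\rho_kx^k$ is nondecreasing, so a large cut stays large until the penalty has grown by a constant factor.

\paragraph{Our contributions}
We prove the following results for $\eps\ge n^{-\Oc(1)}$.
\begin{itemize}
\item[(a)] Algorithm~\ref{alg:one} treats a system $Ax\ge\one$, $x\in Q$, with $N$ rows, $A\ge0$, and width at most $W$.
After $k$ iterations it has either proved infeasibility or reached relative error $\Oc(\log(2+W)\log(N(2+W))/k)$.
It accesses $Q$ only by maximizing separable concave functions.
\item[(b)] Algorithm~\ref{alg:two} solves \eqref{eq:maxmin} to relative error $\eps$ with $\Oc(\log^3n+\eps^{-1}\log^2n)$ such maximizations and $\Ot(m/\eps)$ other operations, provided the data are polynomially bounded.
\item[(c)] For \eqref{eq:atsp}, we find a feasible point of cost at most $(1+\eps)F^\star_{\rm a}$ using $\Ot(1/\eps)$ minimum-cost flow computations.
The total time is $m^{1+o(1)}/\eps$.
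\item[(d)] For \eqref{eq:stsp}, we obtain the same guarantee with $\Ot(m/\eps)$ work and $\Ot(1/\eps)$ depth.
\end{itemize}
The results (b)--(d) hold with high probability.

\paragraph{Comparison}
Several of our ingredients have predecessors.
First, the parameter rule and the merit-function analysis have counterparts in \cite{TZ20}; the joint update of smoothing and step-sizes goes back to Nesterov \cite{Nes05}.
The bounds of \cite{TZ20} involve Euclidean distances and an operator norm, which can be polynomial in $n$ here.
Exponential penalties are classical, see \cite{PST95,TB93}.

Second, our proximal term is an entropy weighted by the current multipliers.
Regularizers of this type come from Sherman's area convexity \cite{She17}.
Boob, Sawlani, and Wang \cite{BSW19} applied them to mixed packing and covering, with a linear dependence on the width.
Chen, Graur, and Sidford \cite{CGS25} combined related methods with convex flow solvers for directed multicommodity flow.
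Our new ingredient is a dual step that discounts over-covered rows exponentially.
It yields an inequality for each single row in which the width does not appear (Lemma~\ref{lem:row}).

Third, we use tree packings to describe near-minimum cuts, as in \cite{CQ17,Kar00,KWY25}.
The algorithms in \cite{CQ17,KWY25} search these trees for individual cuts.
We sum over all the cuts that the trees describe, using a heavy-path numbering as in \cite{BLS20} and a sum-product version of Bentley's rectangle sweep \cite{Ben77}.
Table~\ref{tab:results} lists the best bounds known to us.

\begin{table}[ht]
\centering
\caption{Complexity of approximating the Held--Karp relaxation within a factor $1+\eps$.}\label{tab:results}
\smallskip
\begin{tabular}{llll}
\hline\noalign{\smallskip}
Problem & Work & Depth & Reference\\
\noalign{\smallskip}\hline\noalign{\smallskip}
asymmetric \eqref{eq:atsp} & $\Ot(m^3)$ & -- & via \cite{LSW15}\\
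 & $m^{1+o(1)}/\eps$ & -- & \textbf{Corollary~\ref{cor:atsp}}\\
\noalign{\smallskip}\hline\noalign{\smallskip}
symmetric \eqref{eq:stsp} & $\Ot(m/\eps^2)$ & -- & \cite{CQ17}\\
 & $\Ot(m/\eps^4)$ & $\Ot(1/\eps^4)$ & \cite{KWY25}\\
 & $\Ot(m/\eps)$ & $\Ot(1/\eps)$ & \textbf{Corollary~\ref{cor:stsp}}\\
\noalign{\smallskip}\hline
\end{tabular}
\end{table}

\paragraph{Paper organization}
Section~\ref{sec:prelim} introduces the proximal operator and the merit function.
Section~\ref{sec:general} derives and analyzes the algorithm for general covering constraints.
Section~\ref{sec:cuts} adapts it to cut constraints and applies it to \eqref{eq:atsp} and \eqref{eq:stsp}.
The proofs are in the appendices.

\section{Basic Assumption and Merit Function}\label{sec:prelim}

\paragraph{Basic notation and concepts}
Inequalities between vectors and scalar functions of vectors are understood entrywise.
The entrywise product is $\odot$, and $\one$ is the all-ones vector.
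The notation $\Ot(\cdot)$ hides powers of $\log n$.
``With high probability'' means with probability at least $1-n^{-C}$, for any constant $C$ fixed in advance.
Arithmetic operations, comparisons, rounding, $\exp$, and $\ln$ have unit cost.
The \emph{work} of an algorithm is its number of operations, and its \emph{depth} is the length of the longest chain of dependent operations.
In \eqref{eq:atsp} and \eqref{eq:stsp} we delete loops and keep only the cheapest of any parallel edges, so that $m\le n^2$.

We first study the feasibility problem
\begin{equation}\label{eq:cover}
\text{find }x\in Q\quad\text{such that}\quad Ax\ge\one
\end{equation}
under the following assumption.

\begin{assumption}\label{as:basic}
The set $Q\subseteq[0,U]^m$ is nonempty, compact, and convex, and $A\in\R_+^{N\times m}$.
We are given $\omega>0$ with $\omega A\one\le\one$, and $L\ge\max\{1,\ln(1+W)\}$, where $W:=U/\omega$.
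\end{assumption}

Every $x\in Q$ satisfies $Ax\le W\one$, so $W$ bounds the width of \eqref{eq:cover}.

\paragraph{Proximal operator}
For $t\in[0,U]$, define the shifted entropy
\[
\chi(t):=\frac1L\int_0^t\ln\frac{U+\omega}{r+\omega}\,dr.
\]
By the choice of $L$,
\begin{equation}\label{eq:chi}
0\le\chi'(t)\le1,\qquad 0\le\chi(t)\le t,\qquad \chi''(t)=-\frac1{L(t+\omega)}.
\end{equation}
For $\theta,w\in\R^m_+$, let
\[
\Psi(x;\theta,w):=\ip{\theta,x}+\ip{w,\chi(x)}\qquad\text{and}\qquad\Phi(\theta,w):=\max_{x\in Q}\Psi(x;\theta,w).
\]
The function $\Psi$ is separable and concave in $x$.
We write $\prox^\nu_Q(\theta,w)$ for any point $z\in Q$ with $\Psi(z;\theta,w)\ge\Phi(\theta,w)-\nu$.
The curvature of $\Psi$ is measured by the weighted Hellinger pseudometric
\[
d_w(x,x'):=\Big(\sum_{j=1}^mw_j\big(\sqrt{x_j+\omega}-\sqrt{x'_j+\omega}\big)^2\Big)^{1/2}.
\]
If $a_1,\dots,a_N$ are the rows of $A$ and $q\in\R^N_+$, then
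\begin{equation}\label{eq:split}
d_{A^\top q}(x,x')^2=\sum_{i=1}^Nq_i\,d_{a_i}(x,x')^2.
\end{equation}

\paragraph{Penalty and merit function}
For a penalty parameter $\rho\ge0$, we define
\begin{equation}\label{eq:merit}
q_\rho(x):=\exp\big(\rho(\one-Ax)\big)\qquad\text{and}\qquad
\Lc_\rho(x,\theta):=\|q_\rho(x)\|_1+\Phi\big(\theta,A^\top q_\rho(x)\big).
\end{equation}
The first term of the \emph{merit function} $\Lc_\rho$ penalizes the violation of $Ax\ge\one$.
The second plays the role of the squared distance in a Euclidean analysis.

\section{A New Primal-Dual Algorithm for General Covering Constraints}\label{sec:general}
This section solves \eqref{eq:cover} without using any structure of $A$ or $Q$ beyond Assumption~\ref{as:basic}.

\subsection{Algorithm derivation and one-iteration analysis}
The state consists of a primal point $x^k\in Q$ and a vector $\theta^k\in\R^m_+$ that accumulates dual information.
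One iteration reads
\begin{equation}\label{eq:scheme}
\left\{\begin{array}{lcl}
w^k&:=&A^\top q_{\rho_k}(x^k),\\[0.6ex]
z^k&:=&\prox^\nu_Q(\theta^k,w^k),\\[0.6ex]
\hat x^k&:=&(\rho_kx^k+z^k)/(\rho_k+1),\\[0.6ex]
y^k&:=&\big(\one+A\chi(z^k)\big)\odot q_{\rho_k+1}(\hat x^k),\\[0.6ex]
\theta^{k+1}&:=&\theta^k+\eta A^\top y^k,\\[0.6ex]
\tilde x^{k+1}&:=&\prox^\nu_Q(\theta^{k+1},w^k),\\[0.6ex]
x^{k+1}&:=&(1-\tau_k)x^k+\tau_k\tilde x^{k+1}.
\end{array}\right.
\end{equation}
Its lines have the following roles.
\begin{itemize}
\item Lines 1 and 2 compute a proximal point in the metric defined by the current penalty.
\item Lines 3 and 5--7 form an accelerated step in dual-averaging form.
\item Line 4 defines the multiplier. Its first factor accounts for the dependence of the metric on $x^k$.
Its second factor equals $q_{\rho_k}(x^k)\odot\exp(\one-Az^k)$, so a row that $z^k$ covers many times over has almost no influence on $\theta^{k+1}$.
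\end{itemize}

The next lemma is the main estimate of the paper. It is proved in Appendix~\ref{app:key}.

\begin{lemma}\label{lem:key}
Let Assumption~\ref{as:basic} hold, and suppose that $\tau_k\in(0,1]$,
\begin{equation}\label{eq:cond}
\rho_k=(1-\tau_k)\rho_{k+1},\qquad\tau_k\rho_{k+1}=\eta,\qquad\text{and}\qquad0<\eta\le\frac1{1280L}.
\end{equation}
Then one iteration of \eqref{eq:scheme} satisfies
\begin{equation}\label{eq:key}
\Lc_{\rho_{k+1}}(x^{k+1},\theta^{k+1})\le\Lc_{\rho_k}(x^k,\theta^k)+\eta\ip{y^k,\one}+3\nu.
\end{equation}
\end{lemma}

\subsection{The complete algorithm}
The conditions \eqref{eq:cond} are met by
\begin{equation}\label{eq:rule}
\eta:=\frac1{1280L},\qquad\rho_{k+1}:=\rho_k+\eta,\qquad\tau_k:=\frac\eta{\rho_{k+1}},
\end{equation}
for any $\rho_0\ge0$. Adding a test for infeasibility gives Algorithm~\ref{alg:one}.

\begin{algorithm}[ht]
\caption{(Primal-Dual Algorithm for \eqref{eq:cover}: General Covering Constraints)}\label{alg:one}
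\begin{algorithmic}[1]
\State \textbf{Initialization:} Choose $x^0\in Q$, $\rho_0\ge0$, and an integer $K\ge1$.
\State Set $\theta^0:=0$, \ $\nu:=1/(3K)$, and $B:=(1+W)\|q_{\rho_0}(x^0)\|_1+1$.
\For{$k:=0,1,\dots,K-1$}
\State Compute $\rho_{k+1}$ and $\tau_k$ by \eqref{eq:rule}, and then $\theta^{k+1}$ and $x^{k+1}$ by \eqref{eq:scheme}.
\State\label{step:test} If $\|q_{\rho_{k+1}}(x^{k+1})\|_1>B$, stop and report \textsc{infeasible}.
\EndFor
\State \textbf{Return} $x^K$.
\end{algorithmic}
\end{algorithm}

Two properties of Algorithm~\ref{alg:one} matter for our applications.
\begin{itemize}
\item All its primal iterates lie in $Q$. Constraints placed in $Q$, such as flow conservation, hold exactly.
\item No vector of length $N$ has to be formed. An iteration makes two calls to $\prox^\nu_Q$ and $\Oc(1)$ evaluations of
\begin{equation}\label{eq:access}
\|q_\rho(x)\|_1,\qquad A^\top q_\rho(x),\qquad A^\top\big(q_\rho(x)\odot Av\big)\qquad(x,v\in\R^m_+).
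\end{equation}
\end{itemize}

\subsection{Convergence analysis}
Summing \eqref{eq:key} over the iterations gives the following guarantee; see Appendix~\ref{app:general}.

\begin{theorem}[Width-independent $\Oc(1/k)$ convergence rate]\label{thm:general}
Let Assumption~\ref{as:basic} hold.
Let $x^k$, $k\ge1$, be an iterate of Algorithm~\ref{alg:one}, and put $\bar y^k:=\frac1k\sum_{l<k}y^l$. Then
\begin{equation}\label{eq:main}
\|q_{\rho_k}(x^k)\|_1\le B+k\eta\,\ip{\bar y^k,\one-Au}\qquad\text{for all }u\in Q.
\end{equation}
In addition, the following hold.
\begin{itemize}
\item[\textnormal{(a)}] \textnormal{(Dual certificate).}
If the algorithm reports \textsc{infeasible} at $x^k$, then $\bar y^k\ge0$ and $\ip{\bar y^k,\one-Au}>0$ for all $u\in Q$.
Hence \eqref{eq:cover} has no solution.
\item[\textnormal{(b)}] \textnormal{(Primal convergence).}
Otherwise, $Ax^k\ge(1-\rho_k^{-1}\ln B)\one$. For $\rho_0=0$, this gives
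\[
\min_i\,(Ax^k)_i\ge1-\frac{1280\,L\ln\big(2N(1+W)\big)}{k}.
\]
\item[\textnormal{(c)}] \textnormal{(Monotonicity).} We have $x^k\in Q$ and $\rho_kx^k\ge\rho_0x^0$.
\end{itemize}
\end{theorem}

\begin{remark}[\textit{Arbitrary domains}]
The proof does not require consecutive proximal points to be close in every coordinate.
This is important when $Q$ couples its coordinates, as a set of circulations does.
\end{remark}

\section{A New Primal-Dual Method for Cut Constraints}\label{sec:cuts}
We now turn to \eqref{eq:maxmin}, under the following assumption.

\begin{assumption}\label{as:cuts}
The undirected multigraph $G$ has $n\ge2$ vertices and $m\le n^2$ edges, and $Q\subseteq[0,U]^E$ is compact and convex.
We are given $x^0\in Q$ and $\lambda_0>0$ with $\mc(x^0)\ge\lambda_0$, and an accuracy $\eps\in(0,1)$.
The numbers $U$, $1/\lambda_0$, and $1/\eps$ are at most $n^{\Oc(1)}$.
\end{assumption}

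\subsection{Algorithm derivation and one-stage analysis}
If $A$ had one row for each cut, $\ln N$ would be of order $n$, and we would have no fast way to evaluate \eqref{eq:access}.
We therefore run Algorithm~\ref{alg:one} in stages, each on a family that contains all cuts that are nearly minimum when the stage begins.
The family comes from Karger's tree-packing theorem \cite{Kar00}.
We state it for near-minimum cuts, as it is used in \cite{CQ17,KWY25}; see \cite{GG18,KWY25} for the parallel implementation.

\begin{fact}\label{fact:trees}
There are an absolute constant $\alpha\in(0,1]$ and a randomized algorithm with $\Ot(m)$ work and $\Ot(1)$ depth with the following property.
Given $x\in\R^E_+$ with $\mc(x)>0$, it returns $\Oc(\log n)$ spanning trees.
With high probability, every cut with $x(\delta(S))\le(1+\alpha)\mc(x)$ contains at most two edges of one of these trees.
\end{fact}

A tree describes $\Theta(n^2)$ cuts. The next lemma, proved in Appendix~\ref{app:circuit}, sums over them without listing them.

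\begin{lemma}\label{lem:circuit}
Given $\Oc(\log n)$ spanning trees of $G$, there is a matrix $M\in\{0,1\}^{N\times m}$ with $N=\Oc(n^2\log n)$ such that:
\begin{itemize}
\item[\textnormal{(a)}] every row of $M$ is the incidence vector of a cut, and every cut that contains at most two edges of one of the trees occurs as a row;
\item[\textnormal{(b)}] if $A$ is a positive multiple of $M$, the quantities \eqref{eq:access} can be computed from the trees with $\Ot(m)$ work and $\Ot(1)$ depth.
\end{itemize}
\end{lemma}

Let $\bar N=\Oc(n^2\log n)$ be an a priori bound on $N$. We fix
\begin{equation}\label{eq:global}
\beta:=\frac\alpha4,\qquad\omega:=\frac{\lambda_0}m,\qquad W:=\frac U\omega,\qquad L:=\ln\big(2\bar N(1+W)\big),\qquad\eta:=\frac1{1280L}.
\end{equation}
Then $L=\Oc(\log n)$.
A \emph{stage} receives a point $x\in Q$, a number $\lambda$ with $\lambda_0\le\lambda\le\mc(x)$, and a tolerance $\kappa\in(0,\beta]$.
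It applies Fact~\ref{fact:trees} to $x$, takes $M$ from Lemma~\ref{lem:circuit}, and runs Algorithm~\ref{alg:one} from $x$ with
\begin{equation}\label{eq:stage}
\bar\lambda:=\frac\lambda{1-\kappa},\qquad A:=\frac M{\bar\lambda},\qquad K:=\Big\lceil\frac{2L}{\kappa\eta}\Big\rceil,\qquad\rho_0:=\frac{K\eta}\beta.
\end{equation}
The penalty grows only by the factor $\rho_K/\rho_0=1+\beta$ during a stage.
By Theorem~\ref{thm:general}(c), this protects the cuts that are missing from $M$.
Appendix~\ref{app:stage} proves the resulting estimate.

\begin{lemma}\label{lem:stage}
If a stage reports \textsc{infeasible}, then $\lambda>(1-\kappa)\lambda^\star$.
If it returns $x^K$ and its trees have the property in Fact~\ref{fact:trees}, then $x^K\in Q$ and
\[
\mc(x^K)\ge(1+\beta\kappa/4)\,\lambda.
\]
If $1/\kappa\le n^{\Oc(1)}$, then in every call $\prox^\nu_Q(\theta,w)$ of the stage, $1/\nu$ and the entries of $\theta$ and $w$ are at most $n^{\Oc(1)}$.
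\end{lemma}

\subsection{Parameter update and complete algorithm}
By Lemma~\ref{lem:stage}, a stage either increases $\lambda$ or shows that $\lambda$ is within the current tolerance of $\lambda^\star$.
In the second case we halve the tolerance. This gives Algorithm~\ref{alg:two}.

\begin{algorithm}[ht]
\caption{(Primal-Dual Algorithm for \eqref{eq:maxmin}: Cut Constraints)}\label{alg:two}
\begin{algorithmic}[1]
\State \textbf{Initialization:} Fix the parameters \eqref{eq:global}. Set $x:=x^0$, $\lambda:=\lambda_0$, and $\kappa:=\beta$.
\Loop
\State Run one stage with input $(x,\lambda,\kappa)$.
\If{the stage returns a point $x^K$}
\State Set $x:=x^K$ and $\lambda:=(1+\beta\kappa/4)\lambda$.
\ElsIf{$\kappa>\eps$}
\State Set $\kappa:=\kappa/2$.
\Else
\State \textbf{Return} $(x,\lambda)$.
\EndIf
\EndLoop
\end{algorithmic}
\end{algorithm}

The algorithm does not need to know $\lambda^\star$, and its starting point may be suboptimal by a polynomial factor.

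\subsection{Convergence analysis}
Appendix~\ref{app:cuts} counts the stages and obtains the following bound.

\begin{theorem}[$\Ot(1/\eps)$ iterations of nearly linear cost]\label{thm:cuts}
Under Assumption~\ref{as:cuts}, the following hold with high probability.
\begin{itemize}
\item[\textnormal{(a)}] \textnormal{(Accuracy).} Algorithm~\ref{alg:two} returns $x\in Q$ and $\lambda$ with $\mc(x)\ge\lambda>(1-\eps)\lambda^\star$.
\item[\textnormal{(b)}] \textnormal{(Proximal calls).} It makes $\Oc(\log^3n+\eps^{-1}\log^2n)$ calls $\prox^\nu_Q(\theta,w)$.
In each call, $1/\nu$ and the entries of $\theta$ and $w$ are at most $n^{\Oc(1)}$.
\item[\textnormal{(c)}] \textnormal{(Other operations).} Outside these calls, it has $\Ot(m/\eps)$ work and $\Ot(1/\eps)$ depth.
\end{itemize}
\end{theorem}

\subsection{Application to the Held--Karp relaxation}
For \eqref{eq:atsp}, we let $Q$ be a set of bounded circulations that satisfy one budget constraint.
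Its proximal operator reduces to $\Oc(\log^2n)$ minimum-cost circulation problems, to which we apply the following theorem.

\begin{fact}[{\cite[Theorem 1.1]{CKLPPS22}}]\label{fact:flow}
In a digraph with $m$ arcs whose capacities, costs, and demands are integers of absolute value $m^{\Oc(1)}$, an exact integral minimum-cost flow can be computed in time $m^{1+o(1)}$ with high probability.
\end{fact}

Our two main consequences are proved in Appendix~\ref{app:tsp}. Neither places any restriction on the costs $c\ge0$.

\begin{corollary}[Asymmetric TSP]\label{cor:atsp}
For $n^{-\Oc(1)}\le\eps<1$, a randomized algorithm computes, with high probability, a feasible point $x$ of \eqref{eq:atsp} with $\ip{c,x}\le(1+\eps)F^\star_{\rm a}$ in time $m^{1+o(1)}/\eps$.
More precisely, it solves $\Ot(1/\eps)$ minimum-cost circulation problems with $\Oc(m\log n)$ arcs and polynomially bounded integer data, and it performs $\Ot(m/\eps)$ other operations.
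\end{corollary}

\begin{corollary}[Symmetric metric TSP]\label{cor:stsp}
For $n^{-\Oc(1)}\le\eps<1$, a randomized algorithm computes, with high probability, a feasible point $x$ of \eqref{eq:stsp} with $\ip{c,x}\le(1+\eps)F^\star_{\rm s}$, using $\Ot(m/\eps)$ work and $\Ot(1/\eps)$ depth.
\end{corollary}

\begin{remark}
The factor $m^{o(1)}$ in Corollary~\ref{cor:atsp} comes only from Fact~\ref{fact:flow}.
A nearly linear minimum-cost flow algorithm would give $\Ot(m/\eps)$.
We claim no depth bound in the asymmetric case.
We have not optimized the constants or the logarithmic factors, and we report no numerical experiments.
\end{remark}

\appendix

\section{Some elementary results}
Assumption~\ref{as:basic} is in force throughout this appendix.

\begin{lemma}\label{lem:facts}
\begin{itemize}
\item[\textnormal{(a)}] If $0<\eta\le\frac12$, then $e^{\eta t}-1\le\eta te^{t/2}$ for all $t\in\R$.
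\item[\textnormal{(b)}] If $z=\prox^\nu_Q(\theta,w)$, then every $v\in Q$ satisfies
\[
\Psi(v;\theta,w)\le\Phi(\theta,w)+\nu-\frac1{2L}d_w(v,z)^2.
\]
\item[\textnormal{(c)}] Let $a$ be a row of $A$, let $x,x'\in[0,U]^m$, and let $h\ge d_a(x,x')$. Then
\[
\ip{a,|x'-x|}\le h\big(2\sqrt{1+\ip{a,x}}+h\big)\qquad\text{and}\qquad1+\ip{a,x'}\le\big(\sqrt{1+\ip{a,x}}+h\big)^2.
\]
\end{itemize}
\end{lemma}

\begin{proof}
(a) We have $e^{\eta t}-1\le\eta te^{\eta t}$, and $\gamma\mapsto te^{\gamma t}$ is nondecreasing for either sign of $t$.

(b) For $p,r>0$, the inequality $\ln\sqrt{r/p}\le\sqrt{r/p}-1$ gives $p\ln(p/r)-p+r\ge(\sqrt p-\sqrt r)^2$.
Let $z^\star$ be an exact maximizer of $\Psi(\cdot;\theta,w)$ on $Q$. Put $p_j:=v_j+\omega$ and $r_j:=z_j^\star+\omega$.
By \eqref{eq:chi} and the optimality condition at $z^\star$,
\begin{align*}
\Psi(v;\theta,w)&=\Phi(\theta,w)+\ip{\nabla\Psi(z^\star;\theta,w),v-z^\star}-\frac1L\sum_jw_j\Big(p_j\ln\frac{p_j}{r_j}-p_j+r_j\Big)\\
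&\le\Phi(\theta,w)-\frac1Ld_w(v,z^\star)^2.
\end{align*}
Taking $v=z$ shows that $d_w(z,z^\star)^2\le L\nu$.
For general $v$, it remains to use $d_w(v,z^\star)^2\ge\frac12d_w(v,z)^2-d_w(z,z^\star)^2$.

(c) Put $\Delta_j:=|\sqrt{x'_j+\omega}-\sqrt{x_j+\omega}|$. Then $|x'_j-x_j|\le2\Delta_j\sqrt{x_j+\omega}+\Delta_j^2$.
Multiply by $a_j$, sum over $j$, and apply the Cauchy--Schwarz inequality together with $\ip{a,x+\omega\one}\le1+\ip{a,x}$.
This proves the first inequality. The second follows by adding $1+\ip{a,x}$ to both sides.
\end{proof}

The next inequality is the source of width-independence. Its constant does not depend on the size of $s$ or $s'$.

\begin{lemma}\label{lem:row}
Let $a$ be a row of $A$ and let $z,z',v\in[0,U]^m$. Put
\[
s:=\ip{a,z},\quad s':=\ip{a,z'},\quad b:=\ip{a,\chi(z)},\quad b':=\ip{a,\chi(v)},\quad h:=d_a(z,z')+d_a(z',v).
\]
Then
\[
R:=(1-s')\Big[(1+b')e^{(1-s')/2}-(1+b)e^{1-s}\Big]\le320\,h^2.
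\]
\end{lemma}

\begin{proof}
Put $\sigma:=1+s\ge1$.
By \eqref{eq:chi}, we have $0\le b\le s$ and $0\le b'\le\ip{a,v}$. In particular,
\begin{equation}\label{eq:damp}
(1+b)e^{1-s}\le\sigma e^{2-\sigma}.
\end{equation}
By the triangle inequality, $h$ bounds the $d_a$-distance between any two of $z$, $z'$, and $v$.

\emph{Case 1: $h\ge\frac14$.}
If $s'\le1$, then Lemma~\ref{lem:facts}(c), applied to $(z',v)$, gives
\[
R\le e^{1/2}(1+b')\le e^{1/2}(\sqrt2+h)^2\le e^{1/2}(4\sqrt2+1)^2h^2\le74h^2.
\]
If $s'>1$, we apply Lemma~\ref{lem:facts}(c) to $(z,z')$. With \eqref{eq:damp} and $\sigma^2e^{2-\sigma}\le4$, this gives
\[
R\le(s'-1)(1+b)e^{1-s}\le(\sqrt\sigma+h)^2\sigma e^{2-\sigma}\le(1+h)^2\sigma^2e^{2-\sigma}\le100h^2.
\]

\emph{Case 2: $h<\frac14$.}
Let $r:=h(2\sqrt\sigma+h)$. Since $\chi$ is $1$-Lipschitz, Lemma~\ref{lem:facts}(c) gives $|s'-s|\le r$ and $|b'-b|\le r$. Define
\[
t:=1-s'\qquad\text{and}\qquad D:=\ln\frac{1+b'}{1+b}+s-s'.
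\]
Then $|D|\le2r$ and
\[
R=(1+b)e^{1-s}\cdot t\,\big(e^{D-t/2}-1\big).
\]
We may assume that $R>0$. Then $t/2$ and $D-t/2$ have the same sign, and their sum is $D$.
Consequently, $|D-t/2|\le|D|$ and $t(D-t/2)\le D^2/2$.
Since $|e^\xi-1|\le|\xi|e^{|\xi|}$ for all $\xi\in\R$, we get
\[
t\big(e^{D-t/2}-1\big)\le\tfrac12D^2e^{|D|}\le2r^2e^{2r}.
\]
From $h<\frac14$ and $\sigma\ge1$, we have $r\le\frac94h\sqrt\sigma$ and $2r\le\sqrt\sigma+\frac18\le\frac\sigma2+\frac58$.
Using \eqref{eq:damp} and $\sigma^2e^{2-\sigma/2}\le16$, we conclude that
\[
R\le\tfrac{81}8e^{5/8}\,\sigma^2e^{2-\sigma/2}\,h^2\le162\,e^{5/8}h^2\le320h^2.\qedhere
\]
\end{proof}

\section{Technical proofs in Section~\ref{sec:general}: General covering constraints}

\subsection{The proof of Lemma~\ref{lem:key}: One-iteration analysis}\label{app:key}
Abbreviate $q:=q_{\rho_k}(x^k)$, $q^+:=q_{\rho_{k+1}}(x^{k+1})$, $w:=w^k$, $y:=y^k$, $z:=z^k$, and $z':=\tilde x^{k+1}$.
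The first two conditions in \eqref{eq:cond} give $\rho_{k+1}=\rho_k+\eta$ and
\begin{equation}\label{eq:additive}
\rho_{k+1}x^{k+1}=\rho_kx^k+\eta z'.
\end{equation}
Together with the definition of $\hat x^k$, this yields
\begin{equation}\label{eq:mult}
q^+=q\odot\exp\big(\eta(\one-Az')\big)\qquad\text{and}\qquad y=q\odot\big(\one+A\chi(z)\big)\odot\exp(\one-Az).
\end{equation}

Let $v\in Q$ attain the maximum in $\Phi(\theta^{k+1},A^\top q^+)$. Since $w=A^\top q$, we have the identity
\begin{equation}\label{eq:B1}
\Lc_{\rho_{k+1}}(x^{k+1},\theta^{k+1})=\|q\|_1+\Psi(v;\theta^{k+1},w)+\ip{q^+-q,\one+A\chi(v)}.
\end{equation}
To bound the middle term, we use Lemma~\ref{lem:facts}(b) at $z'$ and the $\nu$-optimality of $z'$, then the update of $\theta$, and finally Lemma~\ref{lem:facts}(b) at $z$:
\begin{align*}
\Psi(v;\theta^{k+1},w)&\le\Psi(z';\theta^{k+1},w)+2\nu-\tfrac1{2L}d_w(z',v)^2\\
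&=\Psi(z';\theta^k,w)+\eta\ip{y,Az'}+2\nu-\tfrac1{2L}d_w(z',v)^2\\
&\le\Phi(\theta^k,w)+\eta\ip{y,Az'}+3\nu-\tfrac1{2L}\big[d_w(z,z')^2+d_w(z',v)^2\big].
\end{align*}
Inserting this into \eqref{eq:B1} gives
\begin{equation}\label{eq:B2}
\Lc_{\rho_{k+1}}(x^{k+1},\theta^{k+1})\le\Lc_{\rho_k}(x^k,\theta^k)+\eta\ip{y,\one}+3\nu+\mathcal T-\tfrac1{2L}\big[d_w(z,z')^2+d_w(z',v)^2\big],
\end{equation}
where
\[
\mathcal T:=\ip{q^+-q,\one+A\chi(v)}-\eta\ip{y,\one-Az'}.
\]

We estimate $\mathcal T$ row by row. Let $s_i,s_i',b_i,b_i',h_i$, and $R_i$ be the quantities of Lemma~\ref{lem:row} for the row $a_i$.
By \eqref{eq:mult} and Lemma~\ref{lem:facts}(a),
\[
\mathcal T=\sum_iq_i\Big[\big(e^{\eta(1-s'_i)}-1\big)(1+b_i')-\eta(1-s'_i)(1+b_i)e^{1-s_i}\Big]\le\eta\sum_iq_iR_i.
\]
Lemma~\ref{lem:row}, the bound $h_i^2\le2d_{a_i}(z,z')^2+2d_{a_i}(z',v)^2$, and \eqref{eq:split} now give
\[
\mathcal T\le640\,\eta\,\big[d_w(z,z')^2+d_w(z',v)^2\big].
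\]
Since $640\eta\le1/(2L)$, the last two terms of \eqref{eq:B2} have a nonpositive sum. This proves \eqref{eq:key}. \qed

\subsection{The proof of Theorem~\ref{thm:general}: $\Oc(1/k)$ convergence rate}\label{app:general}
For $x\in Q$ we have $A\chi(x)\le Ax\le W\one$. Hence $\Lc_{\rho_0}(x^0,0)\le(1+W)\|q_{\rho_0}(x^0)\|_1=B-1$.
Summing \eqref{eq:key} and using $3k\nu\le1$, we obtain
\[
\Lc_{\rho_k}(x^k,\theta^k)\le B+k\eta\ip{\bar y^k,\one}.
\]
On the other hand, $\chi\ge0$ and $\theta^k=k\eta A^\top\bar y^k$. Every $u\in Q$ therefore satisfies
\[
\Lc_{\rho_k}(x^k,\theta^k)\ge\|q_{\rho_k}(x^k)\|_1+\ip{\theta^k,u}=\|q_{\rho_k}(x^k)\|_1+k\eta\ip{\bar y^k,Au}.
\]
These two inequalities give \eqref{eq:main}.

(a) Here $\|q_{\rho_k}(x^k)\|_1>B$, so the last term of \eqref{eq:main} is positive for every $u\in Q$.
Since $\bar y^k\ge0$ by construction, no $u\in Q$ satisfies $Au\ge\one$.

(b) Here each entry $\exp(\rho_k(1-(Ax^k)_i))$ is at most $B$, and we take logarithms.
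If $\rho_0=0$, then $B=N(1+W)+1\le2N(1+W)$ and $\rho_k=k/(1280L)$.

(c) The point $x^k$ is a convex combination of points of $Q$. The inequality follows from \eqref{eq:additive} and $Q\subset\R^m_+$. \qed

\section{Technical proofs in Section~\ref{sec:cuts}: Cut constraints}

\subsection{The proof of Lemma~\ref{lem:circuit}: Summation over cuts}\label{app:circuit}
We construct the rows for one tree $T$. The matrix $M$ is obtained by stacking these blocks, and the quantities \eqref{eq:access} are sums over the blocks.

\emph{The rows.}
Root $T$. By the heavy-path decomposition \cite{ST83}, its edges can be numbered $1,\dots,n-1$ so that every path of $T$ is a union of $\Oc(\log n)$ intervals of numbers.
Let $V_a$ be the set of vertices below the edge $a$, let $V_0:=\emptyset$, and put $J:=\{0,\dots,n-1\}$.
For each ordered pair $(a,b)\in J^2$ with $a\ne b$, we take the incidence vector of $\delta(V_a\triangle V_b)$ as a row.
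The set $V_a\triangle V_b$ is nonempty and omits the root, so this is a cut. Its tree edges are exactly $\{a,b\}\setminus\{0\}$.
Every cut contains a tree edge and is determined by its tree edges. This proves (a), with $n(n-1)$ rows per tree.

\emph{A generating polynomial.}
Consider
\[
Z(p):=\sum_{a\ne b}\ \prod_{e\in\delta(V_a\triangle V_b)}p_e,\qquad p\in\R^E.
\]
Let $P_e\subseteq J$ be the set of edges on the path of $T$ between the ends of $e$.
Then $e\in\delta(V_a\triangle V_b)$ if and only if
\[
(a,b)\in\big(P_e\times(J\setminus P_e)\big)\cup\big((J\setminus P_e)\times P_e\big).
\]
This set is a disjoint union of $\Oc(\log^2n)$ rectangles, that is, products of two intervals.
Give each of them the label $p_e$. Also make each diagonal point $(a,a)$ a rectangle with label $0$.
There are $\Oc(m\log^2n)$ rectangles in all, and $Z(p)$ is the sum over $(a,b)\in J^2$ of the product of the labels of the rectangles that contain $(a,b)$.

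\emph{A circuit for $Z$.}
Build a balanced binary tree whose leaves are the values $b\in J$, so that each node represents an interval.
For each rectangle $I\times I'$, partition $I'$ into $\Oc(\log n)$ node intervals and attach the rectangle to those nodes.
For a node $g$ and $a\in J$, let $\pi_g(a)$ be the product of the labels of the rectangles $I\times I'$ attached to $g$ with $a\in I$. Define
\[
\sigma_g:=\pi_g\ \text{ at a leaf},\qquad\sigma_g:=\pi_g\cdot(\sigma_{g'}+\sigma_{g''})\ \text{ at a node with children }g',g''.
\]
A rectangle $I\times I'$ is attached to exactly one node on the path from the root to $b$ if $b\in I'$, and to none otherwise.
Hence $Z(p)=\sum_{a\in J}\sigma_{\rm root}(a)$.

We store $\pi_g$ and $\sigma_g$ as step functions of $a$.
If $k_g$ rectangles are attached to $g$, then $\pi_g$ has at most $2k_g+1$ pieces.
To compute its values, we attach the intervals $I$ in the same way to a second balanced tree whose leaves are these pieces.
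We multiply the labels at each node of that tree, and then accumulate the products from its root to its leaves.
This takes $\Oc(1+k_g\log n)$ multiplications and depth $\Oc(\log n)$.

The breakpoints of $\sigma_g$ come from the rectangles attached to $g$ or to its descendants, and each piece costs one addition and one multiplication.
An attachment thus creates at most two pieces at each of $\Oc(\log n)$ nodes.
Since $\sum_gk_g=\Oc(m\log^3n)$, we obtain an arithmetic circuit for $Z$ of size $\Oc(m\log^4n)$ and depth $\Oc(\log n)$.
Its wiring does not depend on $p$.
It is built with $\Ot(m)$ work and $\Ot(1)$ depth, using Euler tours for the numbering of $T$, and sorting and binary search for the breakpoints at all nodes in parallel.

\emph{Derivatives.}
Let $A=M/\bar\lambda$ for the block of $T$. Put $p:=\exp(-\rho x/\bar\lambda)$ and $\Gamma(p):=p\odot\nabla Z(p)$.
The entries of $q_\rho(x)$ are $e^\rho$ times the monomials of $Z(p)$. Therefore
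\[
\|q_\rho(x)\|_1=e^\rho Z(p),\qquad A^\top q_\rho(x)=\frac{e^\rho}{\bar\lambda}\Gamma(p),\qquad
A^\top\big(q_\rho(x)\odot Av\big)=\frac{e^\rho}{\bar\lambda^2}\,\frac d{dt}\Gamma\big(p\odot e^{tv}\big)\Big|_{t=0}.
\]
Reverse-mode differentiation \cite{BS83} gives a circuit for $\nabla Z$ whose size is larger by a constant factor.
Its depth is larger by at most a factor $\Oc(\log n)$ if the contributions to each gate are added along a balanced tree.
The derivative in $t$ is computed by carrying a value and its derivative through every gate of this circuit. This proves (b). \qed

\subsection{The proof of Lemma~\ref{lem:stage}: One-stage analysis}\label{app:stage}
Since $\bar\lambda\ge\lambda_0$, we have $\omega A\one\le(\lambda_0/m)(m/\bar\lambda)\one\le\one$.
Also $W\ge1$, because $\lambda_0\le\mc(x^0)\le mU$. Thus $L\ge1$, and Assumption~\ref{as:basic} holds.

If $\lambda^\star\ge\bar\lambda$, then an optimal point $u$ of \eqref{eq:maxmin} satisfies $Au\ge\one$, because every row of $M$ is a cut.
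By Theorem~\ref{thm:general}(a), a report of infeasibility therefore implies $\lambda^\star<\bar\lambda$. This is the first claim.

From $\mc(x)\ge\lambda$ we get $Ax\ge(1-\kappa)\one$. Hence
\begin{equation}\label{eq:Bbound}
B\le2N(1+W)e^{\rho_0\kappa}\le e^{L+\rho_0\kappa}.
\end{equation}
Moreover, \eqref{eq:stage} gives
\begin{equation}\label{eq:rhobound}
2L\le\beta\rho_0\kappa\le2L+1\qquad\text{and}\qquad\rho_K=(1+\beta)\rho_0.
\end{equation}
Suppose that the stage returns $x^K$. If a cut $\delta(S)$ is a row of $M$, then Theorem~\ref{thm:general}(b) yields
\[
1-\frac{x^K(\delta(S))}{\bar\lambda}\le\frac{L+\rho_0\kappa}{(1+\beta)\rho_0}\le\frac{1+\beta/2}{1+\beta}\,\kappa\le\Big(1-\frac\beta4\Big)\kappa.
\]
If it is not a row of $M$, then $x(\delta(S))>(1+4\beta)\lambda$ by Fact~\ref{fact:trees} and Lemma~\ref{lem:circuit}(a).
Theorem~\ref{thm:general}(c) and $\kappa\le\beta\le\frac14$ then give
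\[
x^K(\delta(S))\ge\frac{x(\delta(S))}{1+\beta}\ge\frac{(1+4\beta)(1-\beta)}{1+\beta}\,\bar\lambda\ge\bar\lambda.
\]
In both cases, $x^K(\delta(S))\ge(1-\kappa+\beta\kappa/4)\bar\lambda\ge(1+\beta\kappa/4)\lambda$. This is the second claim.

Finally, \eqref{eq:Bbound} and \eqref{eq:rhobound} show that $B\le n^{\Oc(1)}$, since $\beta$ is an absolute constant.
Iteration $k$ is executed only if $\|q_{\rho_k}(x^k)\|_1\le B$, so $w^k\le(B/\lambda_0)\one$.
By \eqref{eq:chi}, \eqref{eq:mult}, and $(1+s)e^{-s}\le1$, we have $y^k\le e\,q_{\rho_k}(x^k)$.
Hence $\theta^{k+1}\le(eK\eta B/\lambda_0)\one$.
Since $1/\nu=3K=\Oc(L^2/\kappa)$, the last claim follows. \qed

\subsection{The proof of Theorem~\ref{thm:cuts}: Total complexity}\label{app:cuts}
Suppose first that the trees of every stage have the property in Fact~\ref{fact:trees}.
By Lemma~\ref{lem:stage} and induction, $x\in Q$ and $\lambda_0\le\lambda\le\mc(x)\le\lambda^\star$ hold throughout.
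The algorithm stops after a report of infeasibility with $\kappa\le\eps$, which gives (a).

We count the stages for each value of $\kappa$. Exactly one of them reports infeasibility, and each of the others multiplies $\lambda$ by $1+\beta\kappa/4\ge e^{\beta\kappa/8}$.
For $\kappa=\beta$, there are $\Oc(L)$ stages, because $\lambda^\star/\lambda_0\le mU/\lambda_0=W$.
Each later value of $\kappa$ follows a report of infeasibility with tolerance $2\kappa\le\frac14$.
At that moment $\lambda^\star/\lambda<1/(1-2\kappa)\le e^{4\kappa}$, so there are at most $32/\beta+1$ stages with this value.

A stage has $\Oc(L^2/\kappa)$ iterations, and $\kappa\ge\min\{\beta,\eps/2\}$ at all times.
Summing the geometric series gives $\Oc(L^3+L^2/\eps)$ iterations in $\Oc(\log n)$ stages.
Together with Lemma~\ref{lem:stage}, this proves (b). Statement (c) follows from Fact~\ref{fact:trees} and Lemma~\ref{lem:circuit}(b).

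Each stage uses fresh random bits, so Fact~\ref{fact:trees} applies conditionally on the earlier stages.
A union bound over the first $\Oc(\log n)$ stages shows that our supposition holds with high probability. \qed

\subsection{The proofs of Corollaries~\ref{cor:atsp} and \ref{cor:stsp}: The Held--Karp relaxation}\label{app:tsp}
We first implement the proximal operator.
Fix $\theta,w\in\R^E_+$ and $\nu\in(0,1]$ with the bounds of Theorem~\ref{thm:cuts}(b), and write $\Psi(x):=\Psi(x;\theta,w)$.
A Lagrangian bisection removes the budget constraint.

\begin{lemma}\label{lem:budget}
Let $Q=\{x\in Q_0\mid\ip{c,x}\le1\}$, where $c\ge0$, and $Q_0\subseteq[0,U]^E$ is compact, convex, and contains $0$, with $U\le n^{\Oc(1)}$.
Then $\prox_Q^\nu(\theta,w)$ can be computed by maximizing $\Psi(x)-\mu\ip{c,x}$ over $Q_0$, to additive error $\nu/2$, for $\Oc(\log n)$ values $\mu\in[0,n^{\Oc(1)}]$.
\end{lemma}

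\begin{proof}
Let $z(\mu)$ be the computed point. If $\ip{c,z(0)}\le1$, we return $z(0)$.
Otherwise, put $\bar\mu:=U\ip{\one,\theta+w}+1$. We have $\Psi\le\bar\mu-1$ on $Q_0$ and $\Psi(0)=0$.
Comparing $z(\bar\mu)$ with $0$ therefore gives $\ip{c,z(\bar\mu)}\le1$.

Bisection on $[0,\bar\mu]$ finds $\mu_-<\mu_+\le\mu_-+\nu/2$ such that the points $z_\pm:=z(\mu_\pm)$ satisfy $\ip{c,z_-}>1\ge\ip{c,z_+}$.
Choose $t\in[0,1]$ so that $z:=tz_-+(1-t)z_+$ has $\ip{c,z}=1$. Then $z\in Q$. For every $v\in Q$,
\[
\Psi(z_\pm)\ge\Psi(v)-\nu/2+\mu_\pm\big(\ip{c,z_\pm}-1\big).
\]
We average these two inequalities and use the concavity of $\Psi$:
\[
\Psi(z)\ge\Psi(v)-\nu/2+(\mu_+-\mu_-)(1-t)\big(\ip{c,z_+}-1\big)\ge\Psi(v)-\nu.\qedhere
\]
\end{proof}

Over circulations, we reduce concave maximization to linear maximization by piecewise-linear refinement.
Reductions of this kind are classical \cite{HS90}, and \cite{CKLPPS22} also treats convex costs directly.
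We include a short proof so that only Fact~\ref{fact:flow} is needed.

\begin{lemma}\label{lem:flow}
Let $Q_0$ be the set of circulations in $[0,U]^E$, where $U$ is a positive integer.
Let $\psi_e:[0,U]\to\R$ be concave $H$-Lipschitz functions that can be evaluated in $\Oc(1)$ operations, and suppose that $U,H,1/\nu\le n^{\Oc(1)}$.
Then $\sum_e\psi_e(x_e)$ can be maximized over $Q_0$ to additive error $\nu/2$ with $\Oc(\log n)$ minimum-cost circulation computations and $\Ot(m)$ other operations.
Each instance has $\Oc(m\log n)$ arcs and polynomially bounded integer data.
\end{lemma}

\begin{proof}
Put $\gamma:=1/\lceil2m(H+5U)/\nu\rceil$, and call a point of $Q_0$ a \emph{grid point} if its entries are multiples of $\gamma$.
By integrality of circulations, every point of $Q_0$ is entrywise within $\gamma$ of a grid point.
The best grid point $f^\star$ is thus optimal up to $mH\gamma$.

Given a grid point $f$, let $\tilde\psi_e$ interpolate $\psi_e$ linearly at $0$, $U$, $f_e$, and all points $f_e\pm2^i\gamma$, $i=0,1,\dots$, that lie in $[0,U]$.
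The function $\tilde\psi_e$ is concave, lies below $\psi_e$, and has $\Oc(\log n)$ pieces.
Let $\bar f:=(f+f^\star)/2\in Q_0$.
If $f^\star_e\ne f_e$, then some interpolation point $p$ lies between $\bar f_e$ and $f_e^\star$.
Concavity of $\tilde\psi_e$ and of $\psi_e$ gives
\[
\frac{\tilde\psi_e(\bar f_e)-\psi_e(f_e)}{|\bar f_e-f_e|}\ge\frac{\psi_e(p)-\psi_e(f_e)}{|p-f_e|}\ge\frac{\psi_e(f^\star_e)-\psi_e(f_e)}{|f_e^\star-f_e|}.
\]
Hence $\tilde\psi_e(\bar f_e)\ge\frac12\big(\psi_e(f_e)+\psi_e(f_e^\star)\big)$, and this also holds when $f^\star_e=f_e$.

Maximizing $\sum_e\tilde\psi_e$ over $Q_0$ is a minimum-cost circulation problem with one parallel arc for each piece.
The capacity of the arc is the length of the piece, and its cost is minus the slope.
Rounding the costs to multiples of $\gamma$ changes the objective by at most $mU\gamma$ at any point.
After flows and costs are scaled by $1/\gamma$, the data are polynomially bounded integers.
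An integral optimal solution yields a grid point $f^+$.
With $\Delta(f):=\sum_e(\psi_e(f_e^\star)-\psi_e(f_e))$, the preceding estimates give
\[
\Delta(f^+)\le\tfrac12\Delta(f)+2mU\gamma.
\]
We start from $f=0$, where $\Delta(f)\le mUH$. After $\Oc(\log n)$ rounds, $\Delta(f)\le5mU\gamma$.
The total error is then at most $m(H+5U)\gamma\le\nu/2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:atsp}]
Put $\eps':=\eps/4$.

\emph{Scaling and a starting point.}
Let $c_\circ$ be the least number such that the arcs of cost at most $c_\circ$ form a strongly connected spanning subgraph.
Binary search finds it in $\Ot(m)$ time.
Some set $S$ is left only by arcs of cost at least $c_\circ$, so $F^\star_{\rm a}\ge c_\circ$.

In this subgraph, take an out-arborescence and an in-arborescence with a common root.
For each other vertex, send one unit from the root to the vertex along the first, and back along the second.
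The resulting circulation $x^\circ$ is computed from subtree sizes in linear time.
It is feasible for \eqref{eq:atsp} and satisfies $\ip{\one,x^\circ}\le2n^2$.
If $c_\circ=0$, then $x^\circ$ is optimal. Otherwise we scale $c$ so that $c_\circ=1$, which gives $1\le F^\star_{\rm a}\le2n^2$.

\emph{Removing expensive arcs.}
Delete all arcs of cost greater than $2n^3/\eps'$, and let $F'$ be the new optimal value.
Decompose an optimal solution of the original program into weighted simple cycles.
The cycles that use a deleted arc have total weight at most $\eps'/n$.
Each has at most $n$ arcs, so discarding them lowers every $x(\delta^+(S))$ by at most $\eps'$. Therefore
\[
1\le F'\le F^\star_{\rm a}/(1-\eps').
\]
The remaining costs are at most $n^{\Oc(1)}$, and $x^\circ$ uses no deleted arc.

\emph{Bounding the variables.}
An optimal solution of the reduced program is a sum of at most $m$ weighted cycles. Replace every weight larger than $1$ by $1$.
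If a modified cycle leaves $S$, it satisfies the constraint of $S$ by itself. Otherwise $x(\delta^+(S))$ is unchanged.
Hence the reduced program has an optimal solution $x^\star\le m\one$.

\emph{Applying Algorithm~\ref{alg:two}.}
Let $Q_0$ be the set of circulations in $[0,m]^E$, and let $Q:=\{x\in Q_0\mid\ip{c,x}\le1\}$.
Consider \eqref{eq:maxmin} on the underlying undirected multigraph.
Since $x^\star/F'\in Q$, we have $\lambda^\star\ge2/F'$.
Assumption~\ref{as:cuts} holds with $U:=m$, $x^0:=x^\circ/(2n^2)$, $\lambda_0:=n^{-2}$, and accuracy $\eps'$.

Let $(x,\lambda)$ be the output of Algorithm~\ref{alg:two}.
Since $x$ is a circulation, $x(\delta^+(S))=\frac12x(\delta(S))\ge\lambda/2$ for every $S$. Thus $2x/\lambda$ is feasible for \eqref{eq:atsp}, and
\[
\ip{c,2x/\lambda}\le\frac2\lambda\le\frac{F'}{1-\eps'}\le\frac{F^\star_{\rm a}}{(1-\eps')^2}\le(1+\eps)F^\star_{\rm a}.
\]
We evaluate $\prox^\nu_Q$ by Lemmas~\ref{lem:budget} and \ref{lem:flow}, with $\psi_e(t):=(\theta_e-\mu c_e)t+w_e\chi(t)$.
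By \eqref{eq:chi} and Theorem~\ref{thm:cuts}(b), these functions are concave and $n^{\Oc(1)}$-Lipschitz.
Each call therefore needs $\Oc(\log^2n)$ minimum-cost circulations.
Theorem~\ref{thm:cuts} and Fact~\ref{fact:flow}, with a union bound over the polynomially many flow computations, complete the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:stsp}]
Compute a minimum spanning tree by Bor\r{u}vka's algorithm, with $\Ot(m)$ work and $\Ot(1)$ depth.
Let $x^\circ$ be its incidence vector and $c_\circ$ its largest edge cost.
If $c_\circ=0$, then $2x^\circ$ is optimal. Otherwise we scale $c$ so that $c_\circ=1$.
Every edge in the fundamental cut of the most expensive tree edge costs at least $1$, so $F^\star_{\rm s}\ge2$.
Truncating entries at $2$ preserves feasibility, so there is an optimal solution $x^\star\le2\cdot\one$.

Let $Q_0:=[0,1]^E$ and $Q:=\{x\in Q_0\mid\ip{c,x}\le1\}$. Then $x^\star/F^\star_{\rm s}\in Q$, and so $\lambda^\star\ge2/F^\star_{\rm s}$.
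Assumption~\ref{as:cuts} holds with $U:=1$, $x^0:=x^\circ/n$, $\lambda_0:=1/n$, and accuracy $\eps/2$.
For the output $(x,\lambda)$ of Algorithm~\ref{alg:two}, the point $2x/\lambda$ is feasible for \eqref{eq:stsp}.
Its cost is at most $F^\star_{\rm s}/(1-\eps/2)\le(1+\eps)F^\star_{\rm s}$.

Over the box $Q_0$, the problems in Lemma~\ref{lem:budget} split into one problem per edge.
If $w_e=0$, an endpoint of $[0,1]$ is optimal. If $w_e>0$, the maximizer is the projection of
\[
(1+\omega)\exp\big(L(\theta_e-\mu c_e)/w_e\big)-\omega
\]
onto $[0,1]$. A call to $\prox^\nu_Q$ thus has $\Ot(m)$ work and $\Ot(1)$ depth, and Theorem~\ref{thm:cuts} gives the result.
\end{proof}

\end{document}
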